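# The Freiman–Pigaev exponent 4/3 is not optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all finite sets $A,B$ in an abelian group satisfy $|A-B|\le |A+B|^{4/3-1/25860}$. Taking $B=\pm A$ shows that neither exponent in the 1973 inequality $|A+A|^{3/4}\le|A-A|\le|A+A|^{4/3}$ of Freiman and Pigaev is sharp. The same proof lowers the constant in the entropic sum-difference inequality from $3$ to less than $2$. We also lower the upper bound for the Gyarmati–Hennecart–Ruzsa exponent from $4/3$ to less than $5/4$.

## 1. Previous work and new results

All sets are finite and nonempty, and all random variables have finite range.

### Sums versus differences

Freiman and Pigaev [FP] proved that
$$|A+A|^{3/4}\le |A-A|\le |A+A|^{4/3}. \tag{1}$$
Ruzsa [R] wrote in 2016 that these "are still the best exponents known, though there is no reason to expect that either of them is exact". The problem is also discussed in [CPS] and [K, §1.4], and I know of no improvement of either exponent. An example of Hennecart, Robert and Yudin [HRY] shows that $4/3$ cannot be replaced by anything smaller than $\log(1+\sqrt2)/\log 2=1.2715\ldots$.

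For two sets, the classical bound is $|A-B|\le|A+B|^{3/2}$. It follows from Ruzsa's inequality $|A-B||A||B|\le|A+B|^3$ (see [TV]). Combining the latter with Farnamfar's computer-assisted refinement [F] of the Katz–Tao inequality [KT], which builds on work of Tomar, gives the exponent $1.492\ldots$.

**Theorem 1.** *Let $c=1/25860$. For all sets $A,B$ in an abelian group,*
$$|A-B|\le |A+B|^{4/3-c}.$$
*In particular, $|A-A|\le|A+A|^{4/3-c}$ and $|A+A|\le|A-A|^{4/3-c}$.*

Thus neither exponent in (1) is sharp. The value of $c$ has not been optimized, and we do not determine the optimal exponents.

### Entropy

For independent $X,Y$, the entropic Ruzsa distance is
$$d[X;Y]=H(X-Y)-\tfrac12H(X)-\tfrac12H(Y).$$
The sum-difference inequality [T] states that $d[X;-Y]\le 3\,d[X;Y]$. For identically distributed $X,Y$, each of these distances is known to be at most twice the other (see [KM]).

**Theorem 2.** *For all independent random variables $X,Y$ in an abelian group,*
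$$d[X;-Y]\le\Big(2-\frac1{2043}\Big)\,d[X;Y].$$

Replacing $Y$ by $-Y$ gives the reverse comparison. So the constant $2$ for identically distributed variables is not sharp in either direction. By contrast, the exponent $2$ in the corresponding comparisons of $|A+A|/|A|$ and $|A-A|/|A|$ is sharp in both directions [HRY, LL].

### The Gyarmati–Hennecart–Ruzsa exponent

Fix $K>1$. Let $\theta$ be the upper limit of $\log|A-B|/\log|A+B|$ as $|A|\to\infty$, over sets $A,B\subset\mathbb Z$ with $|A+B|\le K|A|$.

Gyarmati, Hennecart and Ruzsa [GHR] proved $1.1446<\theta\le4/3$. The lower bound was raised by AlphaEvolve, Gerbicz and Zheng to $1.1730\ldots$ (see [Z]). The later numerical values known to me are below $1.2$.

**Theorem 3.** *Let $\kappa$ be the least number such that $|A-B|\le|A+B|^\kappa$ for all $A,B\subset\mathbb Z$. Then $\theta=2-1/\kappa$ for every $K>1$. Consequently*
$$1.2135\ldots=2-\frac{\log2}{\log(1+\sqrt2)}\ \le\ \theta\ \le\ \frac54-\frac1{45972}.$$

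### The method

The guiding idea comes from Shkredov [S]: a critical relation between additive energies forces structure. The structure is found by adding a set to the slices $A_p=A\cap(A+p)$, using third-energy counts and the Katz–Koester inclusion [KK]
$$A_p+B\subseteq (A+B)\cap(A+B+p).$$

Here is an informal outline. Suppose that $|A|=|B|=N$ and $|A-B|\approx N^2$.

1. After regularization, each element of $A+A$ or $B+B$ has at most about $|A+B|/N$ representations. The additive energies therefore satisfy
$$\frac{N^4}{|A+B|}\le E(A,B)\le\sqrt{E(A)E(B)}\lesssim N|A+B|.$$
This gives the exponent $4/3$.
2. If $4/3$ is nearly attained, all these energy relations are critical. We show that $A_p+B$ is then almost as large as $A+B$ for suitable popular differences $p$. These differences are thus almost periods of $A+B$.
3. The almost periods behave like a subgroup. Both $A$ and $B$ meet its cosets so heavily that $|A-B|\approx N^2$ is impossible.

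We carry this out with Shannon entropy. Conditionally independent copies are used as in [T] and [GGMT], and gluing copies of a graph with distinct differences goes back to [KT]. The proofs of Theorems 1 and 2 use only basic properties of entropy.

## 2. The main inequality

We write $W\sim W'$ for equality in law. We use submodularity in the following form, also conditionally: if $C$ is a function of $W_1$ and also a function of $W_2$, then
$$H(W_1,W_2)+H(C)\le H(W_1)+H(W_2). \tag{2}$$

To *attach* a new variable to $C$ means to sample it from a prescribed conditional law given $C$, conditionally independently of all variables already defined. A *copy of $W$ over $C$* is a variable $W'$ attached to $C$ with $(W',C)\sim(W,C)$. It satisfies $H(W,W'\mid C)=2H(W\mid C)$.

Let $(X,Y)$ be a possibly dependent pair of random variables in an abelian group, with
$$H(X)=H(Y)=h,\qquad I(X;Y)=\iota .$$
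Let $\sigma$ be a number such that
$$H(X^*+Y^*)\le\sigma\quad\text{whenever } X^*\sim X,\ Y^*\sim Y,\ I(X^*;Y^*)\le\iota. \tag{3}$$
Put
$$\delta=H(X-Y)-h,\qquad \varepsilon=2(\sigma-h)-\delta .$$

**Proposition 4.** *We have $\varepsilon\ge0$ and $\delta\le4085\,\varepsilon+5746\,\iota$.*

**Proof of Theorem 1 from Proposition 4.** For each element of $A-B$ choose one representation $a-b$. Let $(a_1,b_1)$ and $(a_2,b_2)$ be independent and uniform on the chosen pairs. In the product group put $X=(a_1,b_2)$ and $Y=(b_1,a_2)$. Then $H(X)=H(Y)$, and (3) holds with $\sigma=2\log|A+B|$.

Let $\Delta=2\log|A-B|$. Since $X-Y$ determines $(X,Y)$, we have $\Delta=h+\delta=2h-\iota$. Hence $\Delta=2\delta+\iota$ and $2\varepsilon+\iota=4\sigma-3\Delta$. Proposition 4 gives
$$\Delta\le8170\,\varepsilon+11493\,\iota\le11493\,(4\sigma-3\Delta).$$
Therefore $\Delta\le\frac{11493}{8620}\sigma=(\frac43-c)\sigma$. ∎

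**Proof of Theorem 2 from Proposition 4.** Take independent variables $X_1,X_2\sim X$ and $Y_1,Y_2\sim Y$. Apply the proposition to the pair $(X_1,Y_2)$, $(Y_1,X_2)$. Here $\iota=0$, so (3) holds with $\sigma=2H(X+Y)$.

We have $\delta=2d[X;Y]$ and $\sigma-h=2d[X;-Y]$. The inequality $\delta\le4085\varepsilon$ becomes $4086\,d[X;Y]\le8170\,d[X;-Y]$. Now replace $Y$ by $-Y$. ∎

Sections 3–5 prove Proposition 4. Its hypotheses are symmetric in $X$ and $Y$. Set
$$g=H(X,Y\mid X-Y)=h-\delta-\iota=3h-2\sigma+\varepsilon-\iota. \tag{4}$$
Call a pair an *edge* if it has the law of $(X,Y)$. For every edge $(X^*,Y^*)$ and every variable $W$,
$$H(X^*+Y^*)\le\sigma,\qquad H(X^*-Y^*\mid W)\ge H(X^*,Y^*\mid W)-g. \tag{5}$$
Likewise, adjoining an edge to a tuple that determines its difference increases the entropy by at most $g$.

## 3. The energy relation

**Lemma 5.** *If $U,U'$ both have the law of $X$, or both have the law of $Y$, then $H(U\mid U+U')\le\sigma-\delta$, whatever their joint law.*

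*Proof.* By symmetry assume $U,U'\sim X$. Attach $V$ to $U$ so that $(U,V)$ is an edge. Then $I(U';V)\le I(U;V)=\iota$.

Put $T=U+U'$, so that $U'+V=T-(U-V)$. By (3), (5) and (4),
$$\begin{aligned}
\sigma&\ge H(U'+V\mid T)=H(U-V\mid T)\\
&\ge H(U,V\mid T)-g\\
&=H(U\mid T)+(h-\iota)-g=H(U\mid T)+\delta. \qquad∎
\end{aligned}$$

**Lemma 6.** *Let $U\sim X$ or $U\sim Y$. Let $W$ be any variable, and put $\lambda=I(U;W)$. There is a triple $(U_1,U_2,W)$ with $(U_1,W)\sim(U_2,W)\sim(U,W)$ such that*
$$H(U_1,U_2\mid W)\ge2h-2\varepsilon-4\lambda,\qquad H(U_1+U_2)\le\sigma+\varepsilon+2\lambda .$$

*Proof.* Assume $U\sim X$, and take $V\sim Y$ independent of $(U,W)$. Let $(U',V')$ be a copy of $(U,V)$ over $(U+V,W)$. Put $P=U-U'=V'-V$. By (3),
$$H(U,V,P\mid W)=2H(U,V\mid W)-H(U+V\mid W)\ge4h-2\lambda-\sigma .$$
Define
$$E_U=H(P\mid W)+2H(U\mid P,W),\qquad E_V=H(P\mid W)+2H(V\mid P,W).$$
Subadditivity gives
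$$E_U+E_V\ge2H(U,V,P\mid W)\ge8h-4\lambda-2\sigma .$$

Let $(\bar V,\bar V')$ be a copy of $(V,V')$ over $(P,W)$. Then $E_V=H(V,V',\bar V,\bar V'\mid W)$ and $V+\bar V'=\bar V+V'$. By Lemma 5,
$$E_V\le H(V,\bar V')+H(\bar V\mid \bar V+V')\le2h+\sigma-\delta .$$
Consequently
$$E_U\ge6h-3\sigma+\delta-4\lambda. \tag{6}$$

Now let $(\bar U,\bar U')$ be a copy of $(U,U')$ over $(P,W)$, so that $E_U=H(U,U',\bar U,\bar U'\mid W)$. We take $U_1=U$ and $U_2=\bar U'$. Put
$$T=U+\bar U'=\bar U+U',\qquad M=H(U,\bar U'\mid W)=H(\bar U,U'\mid W).$$
Lemma 5 gives $E_U\le M+\sigma-\delta$. With (6), this yields
$$M\ge6h-4\sigma+2\delta-4\lambda=2h-2\varepsilon-4\lambda .$$

By (2), $H(T\mid W)\le2M-E_U$. Also $I(T;W)\le I(U,\bar U';W)\le2h-M$, and $M\le2h-2\lambda$. Hence
$$H(T)\le2h+M-E_U\le3\sigma-2h-\delta+2\lambda=\sigma+\varepsilon+2\lambda. \qquad∎$$

Taking $W$ constant gives $2h\ge2h-2\varepsilon$, which proves $\varepsilon\ge0$. This already gives Theorem 1 with exponent $4/3$ and Theorem 2 with constant $2$.

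**Lemma 7.** *There are variables $U,V$ such that $(U,V)$, $(U,Y)$ and $(X,V)$ are edges, and*
$$H(U,V,X,Y)\ge4h-10\varepsilon-16\iota,$$
$$H(U+X)\le\sigma_1:=\sigma+\varepsilon+2\iota,\qquad H(V+Y)\le\sigma_2:=\sigma+5\varepsilon+8\iota .$$

*Proof.* Apply Lemma 6 to $X$ with $W=Y$. We obtain edges $(X_1,Y)$ and $(X_2,Y)$ with
$$H(X_1,X_2\mid Y)\ge2h-2\varepsilon-4\iota,\qquad H(X_1+X_2)\le\sigma_1 .$$
In particular, $\lambda:=I(Y;X_1,X_2)\le2\varepsilon+4\iota$.

Apply Lemma 6 again, to $Y$ with $W=(X_1,X_2)$. We obtain $Y_1,Y_2$ such that all four pairs $(X_k,Y_l)$ are edges and $H(Y_1+Y_2)\le\sigma+\varepsilon+2\lambda\le\sigma_2$. Moreover,
$$H(X_1,X_2,Y_1,Y_2)\ge(2h-2\varepsilon-4\iota+\lambda)+(2h-2\varepsilon-4\lambda)\ge4h-10\varepsilon-16\iota .$$
Rename $(X_1,Y_1,X_2,Y_2)$ as $(U,V,X,Y)$. ∎

## 4. Sums with slices

Fix the variables of Lemma 7 and write $\Omega=(U,V)$. Let $(X',Y')$ be a copy of $(X,Y)$ over $(\Omega,X+Y)$. Then $(U,V,X',Y')\sim(U,V,X,Y)$ and $X+Y=X'+Y'$. Define
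$$P=X-X'=Y'-Y,\qquad R=X-Y'=X'-Y,$$
and
$$\begin{aligned}
q&=H(X,Y,X',Y'\mid\Omega), &\alpha&=H(X,X'\mid\Omega),\\
\beta&=H(Y,Y'\mid\Omega), &\gamma&=H(X',Y\mid\Omega)=H(X,Y'\mid\Omega).
\end{aligned}$$
Since $H(\Omega)=2h-\iota$, Lemma 7 gives
$$q=2H(X,Y\mid\Omega)-H(X+Y\mid\Omega)\ge4h-\sigma-20\varepsilon-30\iota .$$
By (4), this says
$$q-g\ge h+\sigma-21\varepsilon-29\iota. \tag{7}$$

**Lemma 8.** *We have $H(P)\ge2q-g-2\gamma$ and $\alpha+\beta+2\gamma\ge3q-g$.*

*Proof.* We have $P+R=X-Y$, and $(X,Y,P)$ determines $(X',Y')$. Therefore
$$H(P\mid\Omega)+H(R\mid\Omega)\ge q-g .$$
Two applications of (2) give
$$q+H(P\mid\Omega)\le\alpha+\beta,\qquad q+H(R\mid\Omega)\le2\gamma .$$
The first and third of these inequalities give the first claim. All three together give the second. ∎

The next lemma is the entropic form of the statement that $A_p+B$ is almost as large as $A+B$.

**Lemma 9.** *Put $\eta=114\varepsilon+160\iota$. Then $H(V+X\mid P)\ge\sigma-\eta$.*

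*Proof.* For group-valued $T,W_1,W_2$ with $H(W_1)=H(W_2)=h$, inequality (2) gives
$$\begin{aligned}
H(T,W_1,W_2)&\le H(T,W_1)+H(T,W_2)-H(T)\\
&\le H(T+W_1)+H(T+W_2)+2h-H(T).
\end{aligned} \tag{8}$$
We use three choices.

| $T$ | $W_1,\ W_2$ | $T+W_1,\ T+W_2$ | lower bound for $H(T)$ |
|---|---|---|---|
| $U+P=U-Y+Y'$ | $X',\ Y$ | $U+X,\ U+Y'$ | $\beta-g$ |
| $V+P=V-X'+X$ | $X',\ Y$ | $V+X,\ V+Y'$ | $\alpha-g$ |
| $U+R=U-Y+X'$ | $Y',\ Y$ | $U+X,\ U+X'$ | $\gamma-g$ |

For the lower bound in the first row, apply (5) to the edge $(U,Y)$ and use $H(U)=H(Y')$:
$$H(T)\ge H(U-Y\mid Y')\ge H(U,Y\mid Y')-g=H(Y,Y'\mid U)-g\ge\beta-g .$$
For the second row, condition on $X$ and use the edge $(X',V)$ in the same way. For the third, condition on $X'$ and use the edge $(U,Y)$.

Since $H(T,W_1,W_2)=H(T+W_1,W_1,W_2)$, inequality (8) yields
$$H(U+X,X',Y)\le\sigma+\sigma_1+2h+g-\beta, \tag{9}$$
$$H(V+X,X',Y)\le\sigma+\sigma_2+2h+g-\alpha, \tag{10}$$
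$$H(U+X,Y,Y')\le2\sigma_1+2h+g-\gamma. \tag{11}$$

Let $W$ be either $(X',Y)$ or $(Y,Y')$. The tuple $(U+X,V+X,W)$ determines $U-V$. After adjoining the edge $(U,V)$, it determines all of $U,V,X,Y,X',Y'$. Hence
$$H(U+X,V+X,W)\ge2h-\iota+q-g. \tag{12}$$

First take $W=(X',Y)$, for which $H(W)\ge\gamma$. By (2),
$$H(U+X,V+X,W)+H(W)\le H(U+X,W)+H(V+X,W).$$
Substituting (9), (10) and (12), we obtain
$$\alpha+\beta+\gamma\le2\sigma+\sigma_1+\sigma_2+2h+\iota+3g-q. \tag{13}$$
Subtract this from the second inequality of Lemma 8 and use (7):
$$\gamma\ge4(q-g)-2\sigma-\sigma_1-\sigma_2-2h-\iota\ge2h-90\varepsilon-127\iota. \tag{14}$$

Next take $W=(Y,Y')$, which determines $P$. By (12) and (11),
$$H(V+X\mid P)\ge H(V+X\mid U+X,W)\ge(q-g)+\gamma-g-2\sigma_1-\iota .$$
By (7), (14) and (4), the right side is at least
$$(h+\sigma-21\varepsilon-29\iota)+(2h-90\varepsilon-127\iota)-(3h-2\sigma+\varepsilon-\iota)-2(\sigma+\varepsilon+2\iota)-\iota .$$
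This equals $\sigma-114\varepsilon-160\iota$. ∎

## 5. Almost periods

We first show that an almost period of $X+Y$ cannot have much more entropy than $X$.

**Lemma 10.** *If $T$ and $T+N$ both have the law of $X+Y$, then*
$$H(N)\le h+\varepsilon+2\iota+3I(T;N).$$

*Proof.* Put $J=I(T;N)$. Attach to $T$ an edge $(X^*,Y^*)$ with $X^*+Y^*=T$. Then $I(X^*,Y^*;N)=J$. We have
$$\begin{aligned}
H(X^*+N)&=H(X^*+N\mid Y^*)+I(X^*+N;Y^*)\\
&\le H(T+N)+I(X^*;Y^*)+I(N;Y^*\mid X^*)\\
&\le\sigma+\iota+J .
\end{aligned}$$
The same bound holds for $H(Y^*+N)$. The pair $(X^*+N,Y^*+N)$ determines $X^*-Y^*$, so
$$2(\sigma+\iota+J)\ge H(X^*,Y^*,N)-g=h+\delta+H(N)-J .$$
Since $2\sigma-h-\delta=h+\varepsilon$, the lemma follows. ∎

**Proof of Proposition 4.** We have already shown that $\varepsilon\ge0$. Keep the variables of Section 4.

*Step 1: the variable $P$ has small conditional doubling.* Attach $S$ to $P$ so that $(S,P)\sim(V+X,P)$. By Lemma 9, $I(S;P)\le\eta$. By conditional independence,
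$$H(F\mid S)\ge H(F)-\eta\quad\text{for every function $F$ of }(X,Y,X',Y'). \tag{15}$$

Let $Z$ be a copy of $P$ over $S$. Since $(X,V)$ and $(X',V)$ are edges, each of $S$, $S-P$ and $S-Z$ has the law of $X+Y$. Therefore
$$I(S-P;\,P-Z)\le H(S)-H(S\mid P,Z)=H(P,Z)-2H(P\mid S)\le2\eta .$$
Lemma 10, with $T=S-P$ and $N=P-Z$, gives
$$H(P-Z)\le h+\varepsilon+2\iota+6\eta. \tag{16}$$

*Step 2: add $Z$ to $X$ and $Y$.* Given $S$, the variable $Z$ is independent of $(X,Y,X',Y')$. Since $X-Z=X'+(P-Z)$, inequality (15) gives
$$\begin{aligned}
H(X-Z\mid S)&=H(X-Z\mid X',S)+I(X-Z;X'\mid S)\\
&\le H(P-Z)+I(X;X'\mid S)\\
&\le H(P-Z)+2h-\alpha+\eta .
\end{aligned}$$
Similarly, $Y+Z=Y'-(P-Z)$ gives
$$H(Y+Z\mid S)\le H(P-Z)+2h-\beta+\eta .$$

Each of the pairs $(X-Z,Y)$ and $(X,Y+Z)$ determines $X-Y-Z$, and together they determine $(X,Y,Z)$. By (2),
$$H(X,Y,Z\mid S)+H(X-Y-Z\mid S)\le H(X-Z\mid S)+H(Y+Z\mid S)+2h .$$
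By conditional independence and (15), the left side is at least
$$H(X,Y\mid S)+H(P\mid S)+H(X-Y\mid S)\ge3h+\delta-\iota+H(P)-3\eta .$$
Combining these estimates with (16), we get
$$\delta+H(P)+\alpha+\beta\le3h+\iota+2H(P-Z)+5\eta\le5h+2\varepsilon+5\iota+17\eta. \tag{17}$$

*Step 3: conclusion.* Add the two inequalities of Lemma 8. Using $\gamma\le2h$, (7) and (4), we find
$$H(P)+\alpha+\beta\ge5(q-g)+3g-8h\ge6h-\sigma-102\varepsilon-148\iota .$$
With (17), this gives
$$\delta-(\sigma-h)\le104\varepsilon+153\iota+17\eta .$$
Since $\sigma-h=(\delta+\varepsilon)/2$, we conclude that
$$\delta\le209\varepsilon+306\iota+34\eta=4085\,\varepsilon+5746\,\iota. \qquad∎$$

This completes the proofs of Theorems 1 and 2.

**Remark.** For independent, identically distributed $X,Y$, one direction of Theorem 2 has a better constant. Take $\sigma=H(X+Y)$, and replace Lemma 7 by four independent copies of $X$. Then $\iota=0$, $\sigma_1=\sigma_2=\sigma$, $q=4h-\sigma$ and $\alpha=\beta=\gamma$. Lemma 8 and (13) give $4\gamma\ge3q-g$ and $3\gamma\le4\sigma+2h+3g-q$. Eliminating $\gamma$ yields
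$$H(X-Y)-H(X)\le\tfrac{29}{15}\big(H(X+Y)-H(X)\big).$$

## 6. Proof of Theorem 3

By [HRY] and Theorem 1,
$$\frac{\log(1+\sqrt2)}{\log2}\le\kappa\le\frac{11493}{8620}.$$
It therefore suffices to prove $\theta=2-1/\kappa$.

**Upper bound.** Suppose $|A+B|\le K|A|$. The Plünnecke–Ruzsa inequality [TV] states that $|kB-lB|\le K^{k+l}|A|$ for all integers $k,l\ge0$, where $0B=\{0\}$.

Fix $m\ge1$. The product of the ratios $|(k+1)B|/|kB|$ over $0\le k<m$ is $|mB|$. So for some such $k$, the set $F=kB$ satisfies
$$|F+B|\le K|A|^{1/m}|F|,\qquad |F-B|\le K^m|A| .$$

Put $A^{(t)}=A\cap(F+t)$. Each element of $A$ lies in exactly $|F|$ of these sets. Each element of $A+B$ lies in at most $|F+B|$ of the sets $A^{(t)}+B$. Also $|A^{(t)}-B|$ is at most $|F-B|$ and at most $|A^{(t)}+B|^\kappa$. Hence
$$\begin{aligned}
|F|\,|A-B|&\le\sum_t|A^{(t)}-B|\le|F-B|^{1-1/\kappa}\sum_t|A^{(t)}+B|\\
&\le|F-B|^{1-1/\kappa}\,|F+B|\,|A+B| .
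\end{aligned}$$
Thus $|A-B|\le K^{m+1}|A+B|^{2-1/\kappa+1/m}$. Since $m$ is arbitrary, $\theta\le2-1/\kappa$.

**Lower bound.** We combine Ruzsa's random compression [R, §5] with the construction in [GHR].

Let $1<\tau<\kappa$. There are sets $C,D\subset\mathbb Z$ with $s=|C+D|$ arbitrarily large and $d=|C-D|\ge s^\tau$. To obtain them, take Cartesian powers of one example and embed them in $\mathbb Z$ using a large base.

For $t\in[0,1)$ put $\pi(x)=\lfloor d\{tx\}\rfloor$. Each of the expressions
$$\pi(x+y)-\pi(x)-\pi(y),\qquad \pi(x-y)-\pi(x)+\pi(y)$$
takes at most four values.

For uniformly random $t$, two distinct integers have the same image with probability at most $2/d$. So for some $t$, at most $3d$ ordered pairs of elements of $C-D$ have equal images. By Cauchy–Schwarz, $|\pi(C-D)|\ge d/3$. The sets $C'=\pi(C)$ and $B=\pi(D)$ therefore lie in $[0,d)$ and satisfy
$$|C'+B|\le4s,\qquad|C'-B|\ge d/12 .$$

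Fix an integer $L\ge5/(K-1)$. Put $r=\lfloor d/s\rfloor$ and
$$A=\{1,\dots,Ld\}\cup\bigcup_{j=1}^r(C'+2jd).$$
Then $|A+B|\le(L+1)d+4rs\le(L+5)d\le K|A|$. The set $A-B$ contains $r$ disjoint translates of $C'-B$, so
$$|A-B|\ge rd/12\ge d^{\,2-1/\tau}/24 .$$
Letting $d\to\infty$ gives $\theta\ge2-1/\tau$. Finally let $\tau\to\kappa$. ∎
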